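\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{mainquestion}{Main Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\saw}[1]{(\!(#1)\!)}
\newcommand{\fc}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\RR}{RR}

\title{Unimodular scissors congruence has torsion of every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

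\begin{document}

\begin{abstract}
For every $n$ and every $d\ge4$ we construct rational $d$-polytopes $P$ and $Q$ such that $k$ disjoint copies of $P$ are $\GL_d(\Z)$-equidecomposable with $k$ disjoint copies of $Q$ exactly when $n$ divides $k$. Hence no family of real-valued valuations decides equidecomposability. If the boundaries of the pieces are ignored, the same happens in dimension three, for polytopes on which all Dehn invariants agree. The obstruction comes from class numbers of imaginary quadratic fields. We also compute the scissors congruence group in every dimension, torsion included, as a group of polynomials in floor symbols.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $P\subset\R^3$ be a polytope with vertices in $\frac1{23}\Z^3$. On each residue class $k\equiv u \pmod{23}$ the number $|kP\cap\Z^3|$ is a polynomial in $k$. Call its constant term $c_0(u)$, and weight these constants with the Legendre symbol:
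\[
s(P)=\sum_{u=1}^{22}\Big(\frac{u}{23}\Big)c_0(u).
\]
For the segment $[0,\frac1{23}]$, the square $[0,\frac1{23}]^2$ and the box $[0,\frac1{23}]^2\times[0,\frac3{23}]$ one finds
\[
s=3,\qquad s=3,\qquad s=\tfrac{1355}{529}.
\]
The $3$ is the class number of $\Q(\sqrt{-23})$. We will see that it divides the numerator of $s(P)$ whenever $\dim P\le2$. So $s$ modulo $3$ ignores the walls between the pieces of a dissection, and behaves like a volume with values in $\Z/3$. We show that invariants of this kind separate polytopes which no real-valued valuation can separate.

\subsection{Framework}
All polytopes and all pieces are rational. A \emph{polyhedral set} is a finite union of relatively open simplices, and a map is \emph{unimodular} if it lies in $\GL_d(\Z)\ltimes\Z^d$. Disjoint unions are formed after suitable lattice translations, and $P^{\sqcup k}$ is the disjoint union of $k$ copies of $P$.

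\begin{definition}
Two polyhedral sets in $\R^d$ are \emph{equidecomposable}, written $A\sim B$, if they have finite partitions into relatively open simplices which are unimodularly equivalent in pairs. Two finite unions of $d$-polytopes are \emph{scissors congruent} if the same holds for dissections into closed $d$-simplices with disjoint interiors.
\end{definition}

Let $K_d$ be the group generated by the indicator functions of polyhedral sets in $\R^d$, modulo unimodular maps, and let $[A]$ be the class of $A$. Equivalently, $K_d$ is the Grothendieck group of $\sim$-classes, so $[A]=[B]$ means that $A\sqcup S\sim B\sqcup S$ for some $S$. Cartesian products make $K=\bigoplus_dK_d$ a commutative graded ring. The polytopes of dimension less than $d$ generate a subgroup $L_d\subset K_d$, and $L=\bigoplus_d L_d$ is an ideal. By a \emph{valuation} we mean a homomorphism from $K_d$ to an abelian group. It is \emph{simple} if it vanishes on $L_d$.

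\begin{definition}\label{def:dehn}
A \emph{Dehn invariant} is a simple valuation which on $d$-polytopes has the form $P\mapsto\sum_F\theta(F,C_F)$. Here $F$ runs over the proper faces of $P$, and $C_F\subset\R^d/\aff F$ is the cone of $P$ at $F$. The function $\theta$ takes a polytope $F$ and a full-dimensional rational convex cone in $\R^d/\aff F$ to an element of an arbitrary abelian group. It is required to be unimodularly invariant, additive under dissection of either argument, and zero if the cone contains a line.
\end{definition}

The model is Dehn's sum of $\text{length}\otimes\text{angle}$. By Sydler's theorem~\cite{Sydler}, that sum and the volume decide scissors congruence in Euclidean $3$-space. Both take values in vector spaces, so there is no torsion. Haase and McAllister proposed to look for the same picture over $\Z$.

\begin{mainquestion}[{cf.~\cite[\S1 and \S4]{HM}}]
Which invariants decide the equidecomposability of rational polytopes? Is there a unimodular Dehn--Sydler theorem?
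\end{mainquestion}

For lattice polytopes the Ehrhart polynomial is enough. Erbe, Haase and Santos~\cite{EHS} proved this in dimension three. Liu, Tang and Tao~\cite{LTT} recently proved it in all dimensions, by combining the Betke--Kneser theorem~\cite{BK} with a cancellation argument. For rational polytopes more is needed. Turner and Wu~\cite{TW} found further invariants of polygons, and \cite{EHS} counts the points of a polytope in each orbit of the unimodular group. These additional invariants are again counts, and they leave open whether some larger supply of real-valued valuations is complete.

\subsection{Results and structure of proof}
Our first result is that no such supply exists.

\begin{theorem}\label{thm:main}
For every $n\ge1$ and $d\ge4$ there are rational $d$-polytopes $P,Q\subset\R^d$ such that $P^{\sqcup k}\sim Q^{\sqcup k}$ if and only if $n$ divides $k$.
\end{theorem}

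For $n>1$ these polytopes are not equidecomposable, although every valuation with values in a torsion-free group agrees on them. For dissections the phenomenon starts one dimension earlier, and there it rules out an analogue of Sydler's theorem.

\begin{theorem}\label{thm:sydler}
For every $n\ge1$ and $d\ge3$ there are rational $d$-polytopes $P,Q\subset\R^d$ such that $P^{\sqcup k}$ and $Q^{\sqcup k}$ are scissors congruent if and only if $n$ divides $k$. For $d=3$ they can be chosen so that all Dehn invariants agree on them.
\end{theorem}

The third result gives an invariant that does see everything. Take a variable $x_a$ for each $a\in\Q\cap(0,1]$, and define $x_a$ for all $a\in\Q$ by $x_{a+1}=x_a+x_1$. One should read $x_a$ as $\lfloor ka\rfloor$. With this reading the \emph{carry}
\[
c_{a,b}=x_{a+b}-x_a-x_b
\]
is $0$ or $1$. Let $\Int_d$ be the group of integer-valued polynomials of degree at most $d$ in these variables. Let $J_d\subset\Int_d$ be generated by the products
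\[
\binom{c_{a,b}}{j}f,\qquad a,b\in\Q,\quad 2\le j\le d,\quad f\in\Int_{d-j}.
\]
For a complete unimodular fan $\Sigma$ in $\R^d$, with primitive ray generators $u$, let $\RR_\Sigma((n_u)_u)$ be the Euler characteristic of $\mathcal O(\sum n_uD_u)$ on its toric variety~\cite{CLS}. This is an integer-valued polynomial of degree at most $d$. Given a polytope $P$, choose $\Sigma$ so that $h_P(u)=\max_{y\in P}\langle u,y\rangle$ is linear on each cone. The \emph{formal count} of $P$ is
\[
\fc P=\RR_\Sigma\big((x_{h_P(u)})_u\big)\in\Int_d/J_d .
\]

\begin{theorem}\label{thm:complete}
The formal count is an isomorphism $K_d\cong\Int_d/J_d$. For $d\ge2$, two rational $d$-polytopes in $\R^d$, each containing at least two lattice points, are equidecomposable if and only if they have the same formal count.
\end{theorem}

Substituting $x_a=\lfloor ka\rfloor$ turns $\fc P$ into the Ehrhart function, written as a step polynomial in the sense of~\cite{VW}. So an Ehrhart-equivalence between such polytopes comes from an equidecomposition exactly when it follows from ``carries are $0$ or $1$'' without leaving degree $d$. For a lattice polytope only $x_1$ occurs, and we recover the theorem of~\cite{LTT}.

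\begin{example}
The intervals $[\frac15,\frac65]$ and $[\frac25,\frac75]$ of~\cite{EHS} have the formal counts $x_{1/5}+x_{4/5}+1$ and $x_{2/5}+x_{3/5}+1$. These give the same Ehrhart function, but they are different because $J_1=0$. Their difference $[\{\frac15\}]-[\{\frac25\}]$ will reappear in Section~\ref{sec:proofs}.
\end{example}

The ring $K$ was studied by Hrushovski and Kazhdan~\cite{HK}. They show that points and intervals generate it once one tensors with $\Q$ and inverts $[\{0\}]$; see~\cite{Nicaise} for related rings. Each of these two operations kills the classes behind Theorem~\ref{thm:main}.

Two things are left open. Theorem~\ref{thm:complete} is not an algorithm, since an identity in $J_d$ may use auxiliary variables of any denominator. We also do not know whether Theorem~\ref{thm:main} holds for $d=3$.

Section~\ref{sec:cancel} turns identities in $K_d$ into decompositions of convex polytopes, and Section~\ref{sec:floors} proves Theorem~\ref{thm:complete}. In Section~\ref{sec:vanish} a sum-of-squares identity shows that certain combinations of boxes have finite order in $K_3/L_3$. Section~\ref{sec:class} bounds their orders from below by class numbers. Section~\ref{sec:proofs} deduces Theorems~\ref{thm:main} and~\ref{thm:sydler}.

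\section{From classes to decompositions}\label{sec:cancel}

In this section $d\ge2$. The plan is Zylev's exchange argument~\cite{Zylev}. Its use for lattice polytopes, and the idea of moving cubes by shears away from finitely many rational points, are in~\cite{LTT}. We need a version for rational polytopes and give a full proof.

The \emph{denominator} of $x\in\Q^d$ is the least $n\ge1$ with $nx\in\Z^d$. Since $d\ge2$, points with the same denominator are unimodularly equivalent. Let $\nu_n(A)$ be the number of points of denominator $n$ in $A$. By M\"obius inversion, if $A$ has interior points then there is a $c>0$ with
\begin{equation}\label{eq:count}
\nu_n(A)\ge cn^d\quad\text{for all large }n.
\end{equation}
We say that $n$ is \emph{present} in $A$ if the closure of the interior of $A$ contains a point of denominator $n$. We call $A$ \emph{rich} if every $n$ is present. Richness is preserved by $\sim$. A $d$-polytope with two lattice points is rich, because it contains a copy of $[0,1]$. We write $A\preceq B$ if $A$ is equidecomposable with a subset of $B$.

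\begin{lemma}\label{lem:cone}
Let $C$ be a closed pointed convex cone, $C'$ a non-empty open convex cone, and $n\ge1$. There is a $\gamma\in\GL_d(\Z)$ with $\gamma\equiv1\pmod n$ and $\gamma(C\setminus0)\subset C'$.
\end{lemma}

\begin{proof}
Choose an integer linear form $\ell$ that is positive on $C\setminus 0$, and an integer vector $v\ne0$ in its kernel. Choose an integer vector $v'\in C'$ not parallel to $v$, and an integer form $\ell'$ with $\ell'(v')=0<\ell'(v)$. For large $m$ the shear $x\mapsto x+mn\ell(x)v$ carries $C\setminus0$ into $\{\ell'>0\}$. Follow it by $x\mapsto x+m'n\ell'(x)v'$ with $m'$ large.
\end{proof}

Write $A\prec B$ if there is an $n_0$ such that $A'\preceq B$ for every polyhedral $A'\subset A$ whose closure contains no point of denominator at most $n_0$. This relation is transitive and compatible with disjoint unions.

\begin{lemma}\label{lem:volume}
If $\vol S<\vol Y$ then $S\prec Y$.
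\end{lemma}

\begin{proof}
Let $Z\subset\R^{d-1}$ be compact and polyhedral, with no point of denominator at most $n$. Let $I$ be a closed and $I'$ an open interval with $|I'|>|I|+1/n$. Then
\begin{equation}\label{eq:slide}
Z\times I\preceq Z\times I'.
\end{equation}
Indeed, for $y\in Z$ the group $\Z+\sum\Z y_i$ meets every open interval longer than $1/n$. So $I+\ell(y)\subset I'$ for some integer affine function $\ell$, and this persists near $y$. By compactness we can partition $Z$ into finitely many polyhedral sets and use one shear $(y,t)\mapsto(y,t+\ell(y))$ over each.

Now let $A=\prod I_i$ be a closed box and $B=\prod I_i'$ an open box, with $I_i\subset I_i'$ for $i<d$ and $|I_d'|>|I_d|+1/n$. We claim that $A\prec B$. Let $r_1,\dots,r_k$ be the numbers of denominator at most $n$ in $I_1$. Choose open intervals $O_1,\dots,O_k$ whose closures are disjoint, lie in $I_1'\setminus I_1$, and contain no number of denominator at most $n$. Choose $n'$ with $|O_j|>2/n'$ for all $j$, and put $n_0=nn'$.

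Let $A'\subset A$ be as in the definition of $\prec$. For small $\varepsilon$, the part of $A'$ whose first coordinate is within $\varepsilon$ of $r_j$ lies in $[r_j-\varepsilon,r_j+\varepsilon]\times Z_j$, where $Z_j\subset I_2\times\dots\times I_d$ is compact and has no point of denominator at most $n'$. Use \eqref{eq:slide} in the first coordinate to move this part into $O_j\times Z_j$. After these moves $A'$ lies in a set $Z\times I_d$, where $Z\subset\prod_{i<d}I'_i$ is compact and all its first coordinates have denominator greater than $n$ or are irrational. One more use of \eqref{eq:slide} proves the claim.

Applying the claim to each coordinate in turn gives $A\prec B$ for every closed cube $A$ and every larger open cube $B$. Finally, cover $S$ by small closed cubes and find equally many disjoint, slightly larger, open cubes in $Y$.
\end{proof}

Fix a polyhedral set $P$ with interior points. Call $S$ \emph{$\eta$-small} if $\vol S\le\eta\vol P$ and $\nu_n(S)\le\eta\,\nu_n(P)$ for all $n$.

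\begin{lemma}\label{lem:small}
Let $\eta>0$.
\begin{enumerate}
\item Every $x\in\R^d$ has a neighborhood $U$ such that $U\setminus\{x\}$ is $\eta$-small.
\item Any two rich sets $A,B$ have disjoint rich $\eta$-small subsets $A',B'$.
\end{enumerate}
\end{lemma}

\begin{proof}
A cube of side $s$ has at most $(sn+1)^d$ points of denominator $n$. By \eqref{eq:count} this gives the inequality in (1) for all small $s$ and all $n$ above a fixed bound. Shrinking the cube removes the points other than $x$ with smaller denominators.

For (2), start with disjoint $\frac\eta2$-small open cubes $A'\subset A$ and $B'\subset B$. Only finitely many denominators are absent from them, and we supply these one at a time. Suppose $n$ is absent from $A'$. Choose an open $d$-simplex $\sigma\subset A$ with a vertex $x$ of denominator $n$, add it to $A'$, and delete it from $B'$.

If $x$ was in the closure of the interior of $B'$, it remains there when $\sigma$ is narrow enough. The other denominators present in $B'$ remain present when $\sigma$ is short enough: a fixed cube in $B'$ away from $x$ accounts for almost all of them, and finitely many points different from $x$ account for the rest. Denominators absent from $B'$ are treated symmetrically. By (1) the additions can be made as small as we wish.
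\end{proof}

\begin{lemma}\label{lem:compare}
If $Y$ is rich, $\vol S<\vol Y$, and $\nu_n(S)\le\nu_n(Y)$ for all $n$, then $S\preceq Y$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:small} there is a rich $Y_0\subset Y$ with $\vol S<\vol(Y\setminus Y_0)$. By Lemma~\ref{lem:volume} we have $S\prec Y\setminus Y_0$, with some bound $n_0$. Let $F$ be the finite set of points of denominator at most $n_0$ in the closure of $S$.

For each $x\in F$ and each orthant at $x$, choose an open $d$-simplex in $Y_0$ with a vertex of the same denominator as $x$. We may take these simplices to be pairwise disjoint. An affine map that fixes a point of denominator $n$ is unimodular if its linear part lies in $\GL_d(\Z)$ and is congruent to $1$ modulo $n$. So by Lemma~\ref{lem:cone} each punctured orthant can be mapped, near $x$, into its simplex. Hence $U\setminus F\preceq Y_0$ for a small polyhedral neighborhood $U$ of $F$. Also $S\setminus U\preceq Y\setminus Y_0$.

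We have embedded $S\setminus F$, and its image has no point of denominator at most $n_0$. The hypothesis on $\nu_n$ leaves room for $S\cap F$.
\end{proof}

\begin{proposition}\label{prop:cancel}
If $P$ and $Q$ are rich polyhedral sets with $[P]=[Q]$, then $P\sim Q$.
\end{proposition}

\begin{proof}
There is a set $R$ with $P\sqcup R\sim Q\sqcup R$. By Lemma~\ref{lem:small}(1) and compactness, $R$ can be partitioned into finitely many points and $\frac13$-small sets. We cancel these one at a time. In each step we have
\[
X=A\sqcup S=B\sqcup S',\qquad S\sim S',\qquad P\preceq A,\quad Q\preceq B,
\]
where $S$ is a point or is $\frac13$-small, and we want $A\sim B$. If $T\sim T'$ are disjoint subsets of $X$, exchanging them shows that $X\setminus T\sim X\setminus T'$. This settles the case of a point.

Otherwise take disjoint rich $\frac13$-small sets $A'\subset A$ and $B'\subset B$. Note that $P$ and $Q$ have the same volume and the same numbers $\nu_n$. The set $A\setminus B'$ contains $A'$, so by Lemma~\ref{lem:compare} it contains some $T\sim S$. The set $B\setminus T$ contains $B'$, so it contains some $T'\sim S$. Consecutive members of $S,T,T',S'$ are disjoint. Hence $A=X\setminus S\sim X\setminus S'=B$.
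\end{proof}

A \emph{cap} is a closed $d$-simplex with one facet removed.

\begin{lemma}\label{lem:caps}
Every integer combination of classes of caps equals $[P]-[Q]$ for two rational $d$-polytopes containing $[0,1]^d$.
\end{lemma}

\begin{proof}
List the caps with repetitions, and choose distinct points $p_i$ on the unit sphere, one for each cap. For fixed $i$, the vectors $-p_i$ and $p_j-p_i$ with $j\neq i$ span a pointed cone. By Lemma~\ref{lem:cone} we may assume that they are interior to the cone of the $i$-th cap at its apex. Translate this cap by a lattice vector so that the apex is within $\sqrt d$ of $Tp_i$.

For large $T$ the caps and $[0,1]^d$ are pairwise disjoint and lie in all of the translated cones. Intersect these cones with a large box. Deleting any set of caps from this polytope leaves a convex polytope. Delete those with negative coefficient to get $P$, and those with positive coefficient to get $Q$.
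\end{proof}

\section{Floors and carries}\label{sec:floors}

We use the toric weak factorization theorem~\cite{Morelli,Wlodarczyk,AMR}: two unimodular fans with the same support are joined by a finite sequence of star subdivisions and their inverses, each centered at the sum of the generators of a cone of a unimodular fan.

\begin{lemma}\label{lem:welldefined}
The formal count does not depend on $\Sigma$, and it defines a homomorphism of graded rings $K\to\bigoplus_d\Int_d/J_d$.
\end{lemma}

\begin{proof}
Let $NP$ be a lattice polytope. The admissible fans $\Sigma$ correspond, by projection, to the unimodular fans in $\R^{d+1}$ whose support is the graph of $Nh_P$. By weak factorization it is enough to compare an admissible $\Sigma$ with its star subdivision $\Sigma'$ at $u_0=u_1+\dots+u_r$.

Put $e=n_{u_0}-n_{u_1}-\dots-n_{u_r}$. For a blow-up $\pi$ with smooth center of codimension $r$ and exceptional divisor $D$, we have $R\pi_*\mathcal O(eD)=\mathcal O$ for $0\le e<r$. So $\RR_{\Sigma'}-\RR_\Sigma$ vanishes for these values of $e$. It therefore equals $\sum_{j\ge r}\binom ejf_j$, with $f_j$ integer-valued of degree at most $d-j$. Since $h_P(u_0)=\sum_{i\ge1} h_P(u_i)$, the substitution $n_u=x_{h_P(u)}$ turns $e$ into a sum of $r-1$ carries. Every term of the Vandermonde expansion of $\binom ej$ then has a factor $\binom ci$ with $c$ a carry and $i\ge2$. So the difference lies in $J_d$.

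Invariance under $\GL_d(\Z)$ is clear. Translation by $m\in\Z^d$ adds $\langle u,m\rangle x_1$ to $n_u$, which does not change $\RR_\Sigma$. Product fans give $\fc{P\times Q}=\fc P\fc Q$.

Suppose that $P\cup Q$ is convex. Then $h_{P\cup Q}=\max(h_P,h_Q)$ and $h_{P\cap Q}=\min(h_P,h_Q)$. In a fan that is admissible for all four polytopes, no cone has both a ray with $h_P>h_Q$ and a ray with $h_P<h_Q$. So divisors $D_1,D_2$ supported on these two sets of rays are disjoint, and Riemann--Roch gives the polynomial identity
\[
\RR_\Sigma(n+D_1+D_2)+\RR_\Sigma(n)=\RR_\Sigma(n+D_1)+\RR_\Sigma(n+D_2).
\]
Substituting shows that $\fc{P\cup Q}+\fc{P\cap Q}=\fc P+\fc Q$. A function with this property extends additively to indicator functions, by~\cite{McMullen} applied to the lattices $\frac1N\Z^d$.
\end{proof}

To construct the inverse we use the signed intervals
\[
I(\alpha;t)=\one_{t\le\alpha}-\one_{t\le0},
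\]
which satisfy
\begin{equation}\label{eq:shear}
I(\ell+\alpha;t)=I(\ell;t)+I(\alpha;t-\ell).
\end{equation}
If $\ell$ is an integer affine function of the other coordinates, then $t\mapsto t-\ell$ is unimodular.

Let $z=[\{0\}]\in K_1$. For a polyhedral set $A\subset\R$ put
\[
\Lambda^jA=\{t\in A^j: t_1<\dots<t_j\},\qquad \lambda(A)=\sum_{j\ge0}[\Lambda^jA]\in\prod_j K_j .
\]
Sorting coordinates shows that $\lambda(A\sqcup B)=\lambda(A)\lambda(B)$. The part of $A^k$ where the coordinates have a prescribed order and prescribed coincidences, with $j$ distinct values, has class $z^{k-j}[\Lambda^jA]$. Define $\Theta_d\colon\Int_d\to K_d$ on the binomial basis by
\[
\Theta_d\Big(\prod_a\binom{x_a}{j_a}\Big)=z^{d-\sum j_a}\prod_a\big[\Lambda^{j_a}(0,a]\big].
\]

\begin{lemma}\label{lem:theta}
We have $\Theta_{d+d'}(ff')=\Theta_d(f)\Theta_{d'}(f')$ and $\Theta_d(J_d)=0$.
\end{lemma}

\begin{proof}
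The coefficient of $\binom xk$ in $\binom xi\binom xj$ counts the ways to cover $\{1,\dots,k\}$ by an $i$-set and a $j$-set. Sorting cuts $\Lambda^iA\times\Lambda^jA$ into that many cells of class $z^{i+j-k}[\Lambda^kA]$. This proves the first claim.

By Vandermonde's identity, the map $\ell\mapsto\sum_j\Theta_j\binom\ell j$ now takes sums of integer linear forms to products. It takes $x_a$ to $\lambda((0,a])$ for every $a>0$. So for $a,b>0$ it takes $c_{a,b}$ to $\lambda((a,a+b])/\lambda((0,b])$. Carries depend only on $a$ and $b$ modulo $\Z$, so it suffices to show that this quotient has no terms of degree at least $2$. That is, with $\delta=[(a,a+b]]-[(0,b]]$, we need
\[
[\Lambda^j(a,a+b]]-[\Lambda^j(0,b]]=\delta\cdot[\Lambda^{j-1}(0,b]]\qquad(j\ge1).
\]
Use the coordinates $t=t_1$ and $y=(t_2-t_1,\dots,t_j-t_1)$, and put $s=t_j-t_1$. Both sets on the left lie over $y\in\Lambda^{j-1}(0,b]$. Their fibers are $I(a+b-s;t)-I(a;t)$ and $I(b-s;t)$. Apply \eqref{eq:shear} with $\ell=-s$ to both. The terms $I(-s;t)$ cancel, and after shearing the difference is $I(a+b;t)-I(a;t)-I(b;t)$, as required.
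\end{proof}

\begin{lemma}\label{lem:onto}
The map $\Theta_d$ is surjective.
\end{lemma}

\begin{proof}
A \emph{tower} is a product $\theta_1\cdots\theta_d$ of functions on $\R^d$ in which $\theta_i$ is $\one_{t_i=0}$ or $I(\alpha_i;t_i)$. Here $\alpha_i$ is an affine function of $t_1,\dots,t_{i-1}$ with integer linear part and rational constant term.

We first show that towers lie in the image. For $i=1,\dots,d$ in turn, apply \eqref{eq:shear} repeatedly to $\theta_i$, forwards or backwards, with $\ell=1$ or $\ell=t_j$ for $j<i$. The shears change the later functions $\alpha_k$ but preserve their form. We end with an integer combination of towers in which each $\alpha_i$ is an earlier coordinate or a constant in $(0,1]$. Such a tower is zero, or it is the indicator function of a product of copies of $\{0\}$ and of subsets of cubes $(0,a]^k$ defined by inequalities $t_i\le t_j$. Sorting coordinates puts it in the image.

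It remains to write a polytope in terms of towers. For a complete unimodular fan $\Sigma$ and numbers $h_u$, put
\[
f_{\Sigma,h}(y)=\sum_{\sigma\in\Sigma}(-1)^{\dim\sigma}\prod_{u\in\sigma}\one_{\langle u,y\rangle>h_u},
\]
the product being over the generators of $\sigma$. If $\Sigma$ is admissible for $P$ then $f_{\Sigma,h_P}=\one_P$. Indeed, on the unit sphere the subcomplex induced on the rays with $\langle u,y\rangle>h_P(u)$ is a deformation retract of the convex set defined by that inequality. It is empty for $y\in P$ and contractible otherwise. In particular $f_{\Sigma,0}=\one_{\{0\}}$.

Expanding $\one_{\langle u,y\rangle>h_u}=\one_{\langle u,y\rangle>0}-I(h_u;\langle u,y\rangle)$ gives
\[
f_{\Sigma,h}(y)=\sum_{\tau\in\Sigma}\ \prod_{u\in\tau}I(h_u;\langle u,y\rangle)\sum_{\sigma\supset\tau}(-1)^{\dim\sigma-\dim\tau}\prod_{u\in\sigma\setminus\tau}\one_{\langle u,y\rangle>0}.
\]
The term $\tau=0$ is $\one_{\{0\}}$. For $\tau\ne0$ choose lattice coordinates $y=(t,y')$ with $t=(\langle u,y\rangle)_{u\in\tau}$. The inner sum is then $f_{\Sigma',h'}(y')$, where $\Sigma'$ is the quotient fan at $\tau$ and the $h'_u$ are integer linear forms in $t$. Since $\Sigma'$ is complete and unimodular of smaller dimension, we can repeat the expansion. In the end $\one_P$ is a sum of unimodular images of towers.
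\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
The fan of projective space shows that the simplex $\{y\in\R^j_{\ge0}:\sum y_i\le a\}$ has formal count $\binom{x_a+j}j$, and that $z$ has formal count $1$. Removing the facets $y_i=0$ by inclusion--exclusion gives $\fc{\Lambda^j(0,a]}=\binom{x_a}j$. So $\fc{\Theta_d(f)}\equiv f$ modulo $J_d$ for all $f$. By Lemmas~\ref{lem:theta} and~\ref{lem:onto} the two maps are inverse isomorphisms. The second statement follows from Proposition~\ref{prop:cancel}.
\end{proof}

The set $\Lambda^j(0,a]$ contains $\binom{\lfloor ka\rfloor}j$ points of $\frac1k\Z^j$. This confirms that $x_a=\lfloor ka\rfloor$ gives the Ehrhart function. From now on we regard $x_a$ as an element of $K_1$. Then $[\{a\}]=z+x_a+x_{-a}$ and $c_{a,b}^2=z\,c_{a,b}$.

\section{Classes of finite order}\label{sec:vanish}

Fix an integer $M>1$. For $a\in\frac1M\Z$ put
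\[
\beta_a=M(x_a-x_{-a})-2Ma\,x_1\in K_1 .
\]
This class has length zero. It is odd in $a$ and depends only on $a$ modulo $\Z$. Our torsion classes will be combinations of the products $\beta_a^2\beta_b$.

Modulo $L$ we have $\beta_a\equiv2(Mx_a-Ma\,x_1)$, so $\beta_a+\beta_b-\beta_{a+b}\equiv-2Mc_{a,b}$. Hence
\begin{equation}\label{eq:square}
(\beta_a+\beta_b-\beta_{a+b})^2=0\quad\text{in }K/L.
\end{equation}
Write $\ee(t)=e^{2\pi it}$ and expand $\beta_a=\sum_{\xi\in\Z/M}y_\xi\,\ee(a\xi)$ in $(K/L)\otimes\CC$. Then $y_{-\xi}=-y_\xi$. If $\xi,\eta,\xi+\eta\neq0$, the coefficient of $\ee(a\xi-b\eta)$ in \eqref{eq:square} gives
\begin{equation}\label{eq:three}
y_\xi y_\eta-y_\xi y_{\xi+\eta}-y_{\xi+\eta}y_\eta=0.
\end{equation}
The coefficients with $\eta=0$ give
\begin{equation}\label{eq:betasq}
\beta_a^2=-2\sum_\xi y_\xi^2\,\ee(a\xi).
\end{equation}
Equation \eqref{eq:three} is the three-term relation of modular symbols; compare~\cite{KPT}. The cotangent satisfies it with right-hand side $1$. We treat both cases at once.

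\begin{definition}
A \emph{solution} on a finite abelian group $Z$ is a function $G\colon Z^3\to\CC$, symmetric and odd in each variable, together with an odd function $w\colon Z\to\CC$, such that
\[
E(x,y;v):=G(x,y,v)-G(x,x+y,v)-G(x+y,y,v)
\]
equals $w(v)$ whenever $x,y,x+y\ne0$.
\end{definition}

Given a solution, put $\Psi(x,v)=G(x,x,v)+w(v)$ for $x\ne0$, and $\Psi(0,v)=0$. Put
\[
\kappa(x)=\Psi(x,x),\qquad g(a,b)=w(a)+w(b)+w(c)-G(a,b,c)\quad(c=-a-b).
\]
The function $g$ is symmetric in $a,b,c$ and vanishes if one of them is zero. For $(x,y)\neq(0,0)$ we have
\begin{equation}\label{eq:E}
E(x,y;v)=w(v)-\Psi(x,v)(\one_{y=0}+\one_{x+y=0})-\Psi(y,v)\one_{x=0}.
\end{equation}
The case $v=x$ of the definition, with a direct check of the degenerate cases, gives
\begin{equation}\label{eq:diff}
\Psi(x,y)-\Psi(x,x+y)=g(x,y)-\kappa(x)(\one_{y=0}+\one_{x+y=0}).
\end{equation}
By oddness the sum of $E(x,y;v)$ over all $x,y$ is zero. So \eqref{eq:E} gives
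\begin{equation}\label{eq:trace}
3\sum_x\Psi(x,v)=(|Z|^2-1)\,w(v).
\end{equation}

The next identity is the main step. It is a finite analogue of the evaluation $\sum_{m,n\ge1}(mn(m+n))^{-2}=\zeta(6)/3$, for which see~\cite{Mordell}.

\begin{lemma}\label{lem:squares}
Every solution satisfies
\[
\sum_{a,b}g(a,b)^2=\sum_x\kappa(x)^2+4\sum_x\kappa(x)w(x).
\]
\end{lemma}

\begin{proof}
Let $x,y,v$ range over $Z$, and put $s=-x-y-v$ and
\[
D=G(x,y,v)+G(x,y,s)+G(x,v,s)+G(y,v,s).
\]
Let $N_0,\dots,N_4$ be the sums over $x,y,v$ of $G(x,y,v)$ times, respectively,
\[
G(x,y,v),\quad G(x,x+y,v),\quad G(x,x+y,y+v),\quad G(x+y,y,y+v),\quad G(x,y,s).
\]
Symmetry, oddness and unimodular changes of variables give
\begin{align*}
S_1&:=\textstyle\sum G(x,y,v)\,E(x,y;v)&&=N_0-2N_1,\\
S_2&:=\textstyle\sum G(x,y,v)\,E(x,y;y+v)&&=N_1-N_2-N_3,\\
S_3&:=\textstyle\sum G(x,x+y,y+v)\,E(y,v;x)&&=N_2-N_1-N_4,\\
S_4&:=\textstyle\sum G(x,y,v)\,D&&=N_0+3N_4,\\
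S_5&:=\textstyle\sum G(x+y,y,y+v)\,D&&=N_3-2N_2.
\end{align*}
In the last line the sum $\sum G(x+y,y,y+v)G(x,v,s)$ has dropped out, because the substitution $(x,y,v)\mapsto(x+y,s,y+v)$ changes its sign. It follows that
\begin{equation}\label{eq:five}
S_2-S_1+3S_3+S_4+S_5=0 .
\end{equation}

We now evaluate the same sums using the definition of a solution. Put $H=\sum g^2$ and $X=\sum\kappa w$. By \eqref{eq:diff} we have $\sum_bg(a,b)=2\kappa(a)$, and $g(a,b)=\Psi(a,b)+\Psi(a,c)$ if $a,b,c\ne0$. Hence, summing over $a+b+c=0$,
\[
Y:=\sum g(a,b)G(a,a,b)=\tfrac12H-2X,\qquad Y':=-\sum g(a,b)G(a,b,c)=H-6X.
\]
Insert \eqref{eq:E} into $S_1,S_2,S_3$. The excluded pair $(0,0)$ does no harm, since the factor $G$ vanishes there. The terms with $w$ sum to zero by oddness. In $S_1$ and $S_2$ only $x=-y$ remains, and \eqref{eq:diff} gives
\[
S_2-S_1=-\sum_{y,v}G(y,y,v)\big(\Psi(y,v)-\Psi(y,y+v)\big)=-Y-\sum\kappa^2+X.
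\]
In $S_3$ the terms with $y+v=0$ vanish, and those with $y=0$ are odd in $x$. The terms with $v=0$ give
\[
S_3=\sum_{a+b+c=0}G(a,b,c)\Psi(a,b)=-\tfrac12Y'.
\]

Next, $D=E(x,y;v)+E(x,y;s)+E(v,s;x)+E(v,s;y)$. It follows that
\[
D=w(x)+w(y)+w(v)+w(s)-\one_{x=0}g(y,v)-\one_{y=0}g(x,v)-(\one_{v=0}+\one_{s=0})g(x,y),
\]
where the cases in which one of $x,y,v,s,x+y$ is zero are checked directly. Put $T=\sum G(x,y,v)w(s)$. In $S_4$ and $S_5$ the terms with $w(x),w(y),w(v)$ sum to zero by oddness, and we get
\[
S_4=T+Y',\qquad S_5=-T+2Y+Y'.
\]
Here the two copies of $Y$ come from $x=0$ and $v=0$, and $Y'$ comes from $s=0$. So \eqref{eq:five} reads $Y+\frac12Y'-\sum\kappa^2+X=0$, which is the claim.
\end{proof}

We will also use linear combinations of solutions on various subgroups of $Z$. To such a combination we attach functions $\Psi,\kappa,g,w$ by extending those of the summands by zero and adding. Equation \eqref{eq:diff} remains valid.

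\begin{corollary}\label{cor:periodic}
If such a combination has $\kappa=0$, then $\Psi(x,x+y)=\Psi(x,y)$ for all $x,y\in Z$.
\end{corollary}

\begin{proof}
Polarize Lemma~\ref{lem:squares}. Apply it to one summand and the complex conjugate of another, both restricted to the intersection of their subgroups, and sum over all pairs. This gives $\sum|g|^2=\sum|\kappa|^2+4\operatorname{Re}\sum\kappa\bar w=0$. So $g=0$, and \eqref{eq:diff} applies.
\end{proof}

Let $\saw t=\{t\}-\frac12$ for $t\notin\Z$, and $\saw t=0$ for $t\in\Z$. Let $\chi$ be an odd character modulo $M$ whose conductor $f$ is divisible by every prime factor of $M$. For $m\mid M$ we have the standard formula
\begin{equation}\label{eq:bernoulli}
\sum_{u\in(\Z/M)^\times}\chi(u)\saw{u/m}=\begin{cases}(M/m)B_{1,\chi}&\text{if }f\mid m,\\0&\text{otherwise.}\end{cases}
\end{equation}
The generalized Bernoulli number $B_{1,\chi}$ is non-zero, by Dirichlet's theorem that $L(1,\bar\chi)\ne0$.

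\begin{proposition}\label{prop:vanish}
Let $\chi$ be as above. Let $G$ be a solution on $\Z/M$ with $w=0$, such that $G(ux,uy,uv)=\chi(u)G(x,y,v)$ for all units $u$. Then $\kappa=0$, and hence $G(x,x,x+y)=G(x,x,y)$ for all $x,y$.
\end{proposition}

\begin{proof}
We use induction on $M$. The restriction of $G$ to a proper subgroup is zero unless $f$ divides the order of that subgroup, and in that case the induction hypothesis applies. So $\kappa$ is supported on the units and is a multiple of $\chi$.

Let $u\in\Z/M$ have order $m$. Put $\rho(j)=\frac\pi m\cot\frac{\pi j}m$ for $m\nmid j$, and $\rho(j)=0$ otherwise. By the addition formula,
\[
G_u(ju,ku,lu)=\rho(j)\rho(k)\rho(l),\qquad w_u(ju)=(\pi/m)^2\rho(j)
\]
is a solution on the subgroup generated by $u$. The partial fraction expansion of $\cot\cdot\csc^2$ gives $\kappa_u(x)=\sum_{n\ne0,\ nu=x}n^{-3}$. So the combination
\[
G'=\sum_{e\mid M}\frac{\mu(e)}{e^3}\sum_{u\in(\Z/M)^\times}\chi(u)\,G_{eu}
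\]
has $\kappa'=2L(3,\bar\chi)\,\chi\ne0$. Write $\kappa=\alpha\kappa'$. By Corollary~\ref{cor:periodic}, the function $y\mapsto(\Psi-\alpha\Psi')(x,y)$ has period $x$. It is zero for $x=0$. Therefore
\[
\sum_{x,y}\Psi(x,y)\ee(y/M)=\alpha\sum_{x,y}\Psi'(x,y)\ee(y/M).
\]
The left side is zero by \eqref{eq:trace}. On the right, use \eqref{eq:trace} for each summand, together with $\sum_{j\bmod m}\rho(j)\ee(ju/m)=-2\pi i\saw{u/m}$. Up to the factor $-2\pi^3i/3$, the sum becomes
\[
\sum_{e\mid M}\frac{\mu(e)}{e^3}\Big(1-\frac{e^2}{M^2}\Big)\sum_u\chi(u)\saw{eu/M}
=B_{1,\chi}\sum_{e\mid M/f}\mu(e)\Big(\frac1{e^2}-\frac1{M^2}\Big),
\]
where we used \eqref{eq:bernoulli}. The last sum is $1-M^{-2}$ if $M=f$. Otherwise it is the product of $1-q^{-2}$ over the primes $q$ dividing $M/f$. It is non-zero in both cases, so $\alpha=0$. The final statement is Corollary~\ref{cor:periodic}.
\end{proof}

For each prime $q\mid M$, let $\gamma_q\in(\Z/M)^\times$ be congruent to $1$ modulo the prime-to-$q$ part of $M$. For a set $S$ of such primes, put $\gamma_S=\prod_{q\in S}\gamma_q$.

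\begin{corollary}\label{cor:finite}
For every $a\in\frac1M\Z$, the class
\[
t_a=\sum_S(-1)^{|S|}\,\beta_{\gamma_Sa}^2\,\beta_{\gamma_S/M}
\]
has finite order in $K_3/L_3$.
\end{corollary}

\begin{proof}
We show that every simple valuation $\varphi\colon K_3\to\CC$ vanishes on $t_a$. By \eqref{eq:three}, the function $G(\xi,\eta,\zeta)=\varphi(y_\xi y_\eta y_\zeta)$ is a solution with $w=0$. By \eqref{eq:betasq},
\[
\varphi(t_a)=-2\sum_S(-1)^{|S|}\sum_{\xi,\eta}G(\xi,\xi,\eta)\,\ee(\gamma_Sa\xi+\gamma_S\eta/M).
\]
The right side is linear in $G$, so we may replace $G$ by its component for one character $\chi$ of $(\Z/M)^\times$. This component is again a solution, and it is zero unless $\chi$ is odd. If some prime $q\mid M$ does not divide the conductor, then $\chi(\gamma_q)=1$, and the sets $S$ with and without $q$ cancel in pairs. Otherwise Proposition~\ref{prop:vanish} shows that $G(\xi,\xi,\cdot)$ has period $\xi$. Then every sum over $\eta$ is zero.
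\end{proof}

\begin{lemma}\label{lem:dehn}
If $a\in\frac1M\Z$ and $b$ has denominator $M$, then every Dehn invariant vanishes on $\beta_a^2\beta_b$.
\end{lemma}

\begin{proof}
We may assume $0<a,b<1$. Modulo $L$ we have $\beta_a\equiv2\big(M[0,a]-Ma[0,1]\big)$, and likewise for $b$. Expand the product into boxes; all coefficients are even. A proper face of a box arises by fixing some coordinates at endpoints. There are three cases.

Suppose that some coordinate is fixed at an integer. The reflection in that coordinate is unimodular and fixes the face. The cone and its mirror image form a cone containing a line. So $2\theta=0$, and the face contributes nothing.

Suppose that the first two coordinates are both fixed at $a$. The plane $t_1=t_2$ cuts the cone into two equivalent halves. The shear $t_2\mapsto t_2-t_1$ puts one half into the previous case, so $\theta=0$.

In the remaining case some $t_i$ with $i\le2$ is free, and another coordinate $t_j$ is fixed at $a$ or $b$. Let $m$ be the denominator of $a$. The shear $t_i\mapsto t_i+t_j$ and integer translations can move the face by any multiple of $1/m$ in direction $i$, without changing its cone. So in direction $i$ the intervals $[0,a]$ and $[0,1]$ consist of $ma$ and $m$ equivalent parts. The contributions of $M[0,a]$ and $Ma[0,1]$ therefore cancel.
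\end{proof}

\section{An invariant modulo the class number}\label{sec:class}

Let $-N<-8$ be a fundamental discriminant, with quadratic character $\chi$ and class number $h$. Then $B_{1,\chi}=-h$. Let $\omega$ be the number of prime factors of $N$, and let $p$ be a prime not dividing $N$. For a finite set $S$ of primes, let $R_S$ be the ring of rationals whose denominators have no prime factor in $S$. Call a valuation on $\R^d$ \emph{$S$-stable} if it is invariant under translation by $R_S^d$.

For $a\in\Q$, let $a_N$ be the component of $a\bmod\Z$ in the direct summand $\Z[1/N]/\Z$ of $\Q/\Z$. For an integer $u$ prime to $N$, consider the substitution
\[
x_a\longmapsto-\{ua_N\}.
\]
It sends $x_1$ to $0$ and every carry to $0$ or $1$. Integer-valued polynomials take $\Z[1/N]$-points to $\Z[1/N]$. So by Theorem~\ref{thm:complete} it defines a ring homomorphism $\varepsilon_u\colon K\to\Z[1/N]$. For $t\in K_3$ put
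\[
\varphi(t)=\frac1M\sum_{u\in(\Z/M)^\times}\chi(u)\,\varepsilon_u(t)\in\Z[1/N].
\]
Here $M$ is a multiple of $N$, with the same prime factors, that kills every $a_N$ occurring in a representative of $t$. The value does not depend on $M$. For $N=23$ and the polytopes of the introduction, $s=23\varphi$.

\begin{lemma}\label{lem:simple}
The valuation $\varphi$ is $S$-stable for the set $S$ of prime factors of $N$, and $\varphi(L_3)\subset\frac h4\Z[1/N]$.
\end{lemma}

\begin{proof}
A translation by $R_S^3$ changes the values of $h_P$ on integer vectors by elements of $R_S$. This does not affect their components in $\Z[1/N]/\Z$.

A polytope of dimension less than three is equivalent to some $\{c\}\times P'$. The factor $\varepsilon_u([\{c\}])=\one_{c_N=0}$ does not depend on $u$. The formal count of $P'$ has degree at most two and coefficients in $\frac12\Z$. So $\varepsilon_u([P'])$ is a polynomial of degree at most two in the numbers $\saw{ua_N}$, and its linear coefficients lie in $\frac14\Z$. The constant and quadratic terms are even in $u$, and contribute nothing because $\chi$ is odd. The linear terms are handled by \eqref{eq:bernoulli}.
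\end{proof}

So $\varphi$ induces a simple valuation $\bar\varphi$ with values in the $p$-group $\Q/\frac h4\Z_{(p)}$. To see that it is far from zero on one of the classes $t_a$, we quote two results.

\begin{theorem}[Washington~\cite{Washington}; see also Sinnott~\cite{Sinnott}]\label{thm:washington}
Let $l\ne p$ be primes, $n\ge1$, and $\chi_0$ a Dirichlet character. Fix an extension of $v_p$ to $\overline\Q$. For all but finitely many characters $\psi$ of $l$-power conductor with $\chi_0\psi(-1)=(-1)^n$, the number $\frac12L(1-n,\chi_0\psi)=-B_{n,\chi_0\psi}/2n$ has valuation zero.
\end{theorem}

\begin{theorem}[Yamamoto~\cite{Yamamoto}]\label{thm:yamamoto}
For every $n$ and every prime $p$ there are infinitely many imaginary quadratic fields in which $p$ splits and whose class group has an element of order $n$.
\end{theorem}

\begin{proposition}\label{prop:order}
Let $p$ be a prime and $k\ge1$. One can choose $N$, $M$, the $\gamma_q$ and $a$ so that $\bar\varphi(t_a)$ has order at least $p^k$.
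\end{proposition}

\begin{proof}
By Theorem~\ref{thm:yamamoto}, choose $N>8$ prime to $p$ with an ideal class of order $p^{k+10}$. The class group has $2$-rank $\omega-1$ by genus theory. So for every $p$, including $p=2$,
\begin{equation}\label{eq:h}
v_p(h)\ge k+v_p(2^{\omega+8}).
\end{equation}
Let $l$ be an odd prime factor of $N$; it divides $N$ exactly once. By Theorem~\ref{thm:washington} there is an even character $\psi$ of conductor $l^j$, with $j\ge2$, such that $B_{2,\psi}/4$ and $B_{1,\chi\bar\psi}/2$ both have valuation zero. Put $M=Nl^{j-1}$, which is the conductor of $\chi\bar\psi$. Each local component of $\chi$ is non-trivial, so we can choose all $\gamma_q$ with $\chi(\gamma_q)=-1$.

Since $\varepsilon_u(\beta_a)=-2M\saw{ua}$, we get
\[
\varphi(t_a)=-2^{\omega+3}M^2\,W(a),\qquad W(a)=\sum_{u\in(\Z/M)^\times}\chi(u)\saw{ua}^2\saw{u/M}.
\]
Summing against $\psi$ separates the two factors:
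\[
\sum_{i\bmod l^j}\psi(i)\,W(i/l^j)=l^{-j}B_{2,\psi}\,B_{1,\chi\bar\psi}.
\]
The right side has valuation $v_p(8)$. So some $a=i/l^j$ has $v_p(W(a))\le v_p(8)$, and hence $v_p(\varphi(t_a))\le v_p(2^{\omega+6})$. By \eqref{eq:h} this is at most $v_p(h/4)-k$.
\end{proof}

\section{Assembling the examples}\label{sec:proofs}

For a prime $q\ge5$ put $r_q=[\{\frac1q\}]-[\{\frac2q\}]\in K_1$. The points $(\frac1q,c)$ and $(\frac2q,c)$ have the same denominator, so $r_q\cdot[\{c\}]=0$ for every $c\in\Q$. The classes $[\{c\}]$ generate the ideal $L$. Hence
\begin{equation}\label{eq:kill}
r_q\cdot L=0.
\end{equation}
We carry $\bar\varphi$ to higher dimensions by evaluating it on hyperplanes, in the manner of Hadwiger's invariants.

\begin{lemma}\label{lem:raise}
Let $\phi$ be a simple $S$-stable valuation on $\R^m$, and let $q\ge5$ be a prime outside $S$. There are $(S\cup\{q\})$-stable valuations $\phi',\phi''$ on $\R^{m+1}$, with $\phi'$ simple, such that
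\[
\phi'(t\cdot x_{1/q})=\phi''(t\cdot r_q)=\phi(t)
\]
for every integer combination $t$ of boxes whose vertices have denominators prime to $q$.
\end{lemma}

\begin{proof}
Put $R=R_{S\cup\{q\}}$ and $\Gamma=\GL_{m+1}(\Z)\ltimes R^{m+1}$. Let $H_0$ be the hyperplane on which the last coordinate is $\frac1q$. Since $\frac2q\notin R$, the stabilizer of $H_0$ in $\Gamma$ preserves its two sides. It acts on $H_0=\R^m$ through $\GL_m(\Z)\ltimes R_S^m$.

Let $f$ be an integer combination of indicator functions of polytopes, and let $H$ be a hyperplane in the $\Gamma$-orbit of $H_0$. Move $H$ to $H_0$ by an element of $\Gamma$. Let $f_H^0$ be the restriction of the transformed function to $H_0$, and let $f_H^-,f_H^+$ be its limits from below and above. The values of $\phi$ on these three functions do not depend on the element used. Put
\[
\phi'(f)=\sum_H\phi(f_H^--f_H^+),\qquad\phi''(f)=\sum_H\phi(f_H^0-f_H^+).
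\]
Since $\phi$ is simple, for a polytope only the hyperplanes spanned by its $m$-dimensional faces contribute. So the sums are finite. They are $\Gamma$-invariant, and $\phi'$ is simple.

A hyperplane in the orbit has the form $\langle u,y\rangle=c$ with $u$ primitive and $c\in\pm\frac1q+R$. This excludes $c=\frac2q$ and every $c$ with denominator prime to $q$. So for $t\cdot x_{1/q}$ and $t\cdot r_q$ only $H_0$ contributes, and it gives $\phi(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sydler}]
Fix a prime power $p^k$ and take $t_a$ from Proposition~\ref{prop:order}. Choose distinct primes $q_4,q_5,\ldots\ge5$ not dividing $N$, and put
\[
t^{(d)}=t_a\cdot x_{1/q_4}\cdots x_{1/q_d}\in K_d .
\]
By Corollary~\ref{cor:finite} this class has finite order modulo $L_d$. Repeated use of Lemma~\ref{lem:raise} gives a simple valuation that sends it to $\bar\varphi(t_a)$. So its order is divisible by $p^k$, and a multiple has order exactly $p^k$. Adding such classes for the prime powers in $n$ gives a class $\tau$ of order $n$ in $K_d/L_d$.

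Modulo $L_d$ every class is a combination of caps. So Lemma~\ref{lem:caps} gives rich $d$-polytopes with $[P]-[Q]\equiv\tau$. If $P^{\sqcup k}$ and $Q^{\sqcup k}$ are scissors congruent, then $k\tau\in L_d$, and $n$ divides $k$. Conversely, if $n$ divides $k$, then $[P^{\sqcup k}\sqcup A]=[Q^{\sqcup k}\sqcup B]$ for some sets $A,B$ of dimension less than $d$. Proposition~\ref{prop:cancel} gives an equidecomposition, and the closures of its $d$-dimensional pieces give a scissors congruence. For $d=3$ all Dehn invariants vanish on $\tau$, by Lemma~\ref{lem:dehn}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
With the same notation, consider $t^{(d-1)}\cdot r_q\in K_d$ for $q=q_d$. By \eqref{eq:kill} it has finite order. By Lemma~\ref{lem:raise} some valuation sends it to $\bar\varphi(t_a)$, so its order is divisible by $p^k$. Multiples and sums of such classes give a class $\tau$ of order $n$ in $K_d$.

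We check that $\tau$ is a combination of caps. By \eqref{eq:kill}, the product $t^{(d-1)}\cdot r_q$ is a combination of differences $[\sigma\times\{\frac1q\}]-[\sigma\times\{\frac2q\}]$, where $\sigma$ is a closed $(d-1)$-simplex. The difference of two facets of a $d$-simplex is a difference of two caps. Any two $(d-1)$-simplices in $\R^d$ are joined by a chain of such pairs: exchange their vertices, one at a time, for those of a generic rational $(d-1)$-simplex.

So Lemma~\ref{lem:caps} gives rich $d$-polytopes with $[P]-[Q]=\tau$. By Proposition~\ref{prop:cancel}, we have $P^{\sqcup k}\sim Q^{\sqcup k}$ if and only if $k\tau=0$, that is, if and only if $n$ divides $k$.
\end{proof}

\end{document}
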